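\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Transition Fronts in General Incompressible Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider reaction-diffusion equations in a cylinder, with a homogeneous non-negative reaction and an incompressible flow that has no spatial structure. We show that every steady or time-periodic flow admits a transition front, whatever the reaction. For general unsteady flows we determine the reactions for which this remains true: they are exactly the degenerate monostable ones. In particular, an arbitrarily weak smooth flow can destroy all Fisher-KPP transition fronts, and a single moving vortex can destroy all ignition fronts. Previous existence results for incompressible flows required periodicity along the cylinder.
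\end{abstract}

\section{Introduction and main results}

\subsection*{Fronts in spatially periodic flows}

The basic model of a premixed flame in a channel is
\begin{equation}\label{main}
u_t+q(t,z)\cdot\nabla u=\Delta u+f(u)\quad\text{in }\Omega=\R\times\omega,\qquad \partial_\nu u=0\quad\text{on }\partial\Omega.
\end{equation}
Here $\omega\subset\R^{d-1}$ is a smooth bounded domain, $d\ge2$, $z=(x,y)\in\R\times\omega$, and solutions take values in $[0,1]$. By a {\it flow} we mean a bounded Lipschitz vector field $q$ on $\R\times\bar\Omega$ with $\nabla\cdot q=0$ in $\Omega$ and $q\cdot\nu=0$ on $\partial\Omega$. Its {\it flux}
\[
\Phi(t)=\frac1{|\omega|}\int_\omega q_1(t,x,y)\,dy
\]
does not depend on $x$. The {\it reaction} $f$ is Lipschitz, and for some $\theta\in[0,1)$,
\[
f=0\ \text{ on }[0,\theta]\cup\{1\},\qquad f>0\ \text{ on }(\theta,1).
\]
We assume that $f'(0)$ exists, and that $f(u)=f'(0)u+O(u^2)$ if $f'(0)>0$. The reaction is of {\it ignition} type if $\theta>0$ and {\it monostable} if $\theta=0$. A monostable reaction is {\it degenerate} if $f'(0)=0$, as are the Arrhenius and Zeldovich reactions. It is {\it KPP} if $f(u)\le f'(0)u$.

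Traveling fronts for $q=0$ go back to \cite{Fisher,KPP}, see also \cite{AW}. They were constructed for shear flows in \cite{BLL,BN}. Pulsating fronts were obtained for steady periodic flows in \cite{Xin,BH}, and for space-time periodic flows in \cite{NRX,Nadin}.

\subsection*{Transition fronts in general flows}

Without periodicity one looks for transition fronts in the sense of Berestycki and Hamel \cite{BH2}. A {\it right-facing transition front} is a global in time solution of \eqref{main} for which there is $X:\R\to\R$ with
\begin{equation}\label{front}
\lim_{x\to-\infty}u(t,X(t)+x,y)=1,\qquad \lim_{x\to+\infty}u(t,X(t)+x,y)=0,
\end{equation}
uniformly in $(t,y)$. For a {\it left-facing} front the two limits are exchanged. The uniformity says that the width of the reaction zone stays bounded.

Much is known when the disorder is in the reaction. Ignition fronts exist on the line \cite{MRS,NR}, and Zlato\v s \cite{Z13} constructed them in cylinders, together with fronts for weakly unstable monostable reactions. He allows a flow, but it must be steady, spatially periodic and of zero flux. KPP fronts on the line may fail to exist \cite{NRRZ}, but do exist under a spectral condition \cite{NRRZ,Z12}, also for some other monostable reactions \cite{TZZ}. See \cite{Z17,LXZZ,DHH} for further obstructions caused by inhomogeneous reactions. Nadin and Rossi \cite{NaRo} constructed KPP fronts for coefficients with arbitrary time dependence, again assuming spatial periodicity, and asked when the key step of their construction survives without it.

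This leaves open the basic question for \eqref{main}: do fronts exist when the flow itself is disordered? To our knowledge, the answer has not been known for any type of reaction, even for steady flows. We answer it here for all three types.

\subsection*{Existence of transition fronts}

Our first result places no restriction on the flow.

\begin{theorem}\label{T1}
If $f$ is degenerate monostable, then \eqref{main} has a right-facing and a left-facing transition front for every flow $q$. The rates of convergence in \eqref{front} depend only on $f$, $\omega$ and $\|q\|_\infty$.
\end{theorem}

For the other reactions we need periodicity in time, but none in space. Steady flows are of course included.

\begin{theorem}\label{T2}
Let the flow $q$ be $T$-periodic in $t$, and let $\bar\Phi=T^{-1}\int_0^T\Phi$.

(i) If $f$ is monostable, then there are a right-facing and a left-facing transition front.

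(ii) If $f$ is an ignition reaction, then there is a right-facing transition front if $\bar\Phi\ge0$, and a left-facing one if $\bar\Phi\le0$.
\end{theorem}

{\it Remarks.} 1. Neither result needs the flow to be small, and no KPP condition is imposed.

2. In Theorems \ref{T1} and \ref{T2}(ii) we also show that solutions with step initial data have bounded width, see Proposition \ref{Pwidth}. We do not address uniqueness or stability of the fronts.

\subsection*{Non-existence of transition fronts}

We next show that time periodicity cannot be dropped from Theorem \ref{T2} for any reaction not covered by Theorem \ref{T1}. The sign condition in Theorem \ref{T2}(ii) cannot be dropped either. The flows below are smooth, with bounded derivatives of all orders.

\begin{theorem}\label{T3}
(i) If $f'(0)>0$, then for every $\omega$ there is a flow with zero flux for which \eqref{main} has no transition front. If $f$ is KPP, this flow can be taken arbitrarily small in any given $C^m$ norm.

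(ii) Let $f$ be an ignition reaction, and let $\omega$ contain a ball of a large enough radius, depending on $f$ and $d$. Then there is a flow with zero flux for which \eqref{main} has no transition front. There is also a steady flow with $\Phi<0$ for which it has no right-facing one.
\end{theorem}

\begin{corollary}
A reaction admits a transition front in every cylinder and every flow if and only if it is degenerate monostable.
\end{corollary}

Let us explain why degenerate monostable reactions stand apart. When $f'(0)>0$, a nearly flat tail ignites almost simultaneously on a long stretch of the channel. Stirring increases the effective diffusivity \cite{Taylor}, and a stirred region whose edge slowly comes to rest flattens every incoming tail. When $\theta>0$, a fast vortex can carry a burning pocket away from the main flame, because its wake is too cold to ignite. A degenerate monostable reaction is too weak near $0$ for the first mechanism, and it ignites every long wake, which rules out the second.

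Section \ref{S2} collects estimates valid in all flows. Theorems \ref{T1} and \ref{T2}(ii) are proved in Section \ref{S3}, Theorem \ref{T2}(i) in Section \ref{S4}, and Theorem \ref{T3} in Sections \ref{S5} and \ref{S6}.

\section{Estimates in arbitrary flows}\label{S2}

We extend $f$ by $0$ outside $[0,1]$, denote its Lipschitz constant by $K$, and let
\[
\cL=\partial_t+q\cdot\nabla-\Delta,\qquad M=\|q\|_\infty,\qquad \theta_1=\frac{1+\theta}2,\qquad \theta_0=\frac{\theta+\theta_1}2 .
\]
The Neumann condition is always understood. Conditions on $x$ alone are meant for all $y\in\bar\omega$. The reflection $x\mapsto-x$ maps flows to flows and exchanges the two kinds of fronts.

Besides the comparison principle, we use two standard facts, valid up to the boundary \cite{Lieb}. From one unit of time after the initial time, solutions are Lipschitz in $z$ and H\"older in $t$, and they satisfy the Harnack inequality $u(t+1,z')\ge c_Ru(t,z)$ for $|z-z'|\le R$. The constants depend only on $K$, $M$, $\omega$ and, in the last case, $R$.

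If $u,\tilde u$ are solutions and $u(t,\cdot)\ge\tilde u(t,\cdot)$ for $|x-x_0|\le R$, then
\begin{equation}\label{local}
u(t+s,z)\ge\tilde u(t+s,z)-2e^{(K+M+1)s-R}\cosh(x-x_0)\qquad(s\ge0),
\end{equation}
because the right side is a subsolution. Taking for $\tilde u$ a solution of $\xi'=f(\xi)$ gives the following.
\begin{itemize}
\item[(U)] For $a>\theta$ and $\eps,T_0>0$ there are $\tau,R$ such that $u(t,\cdot)\ge a$ for $|x-x_0|\le R$ implies $u(t+s,x_0,\cdot)\ge1-\eps$ for all $s\in[\tau,\tau+T_0]$.
\end{itemize}

Incompressibility enters through a weighted energy estimate.

\begin{lemma}\label{Lenergy}
There is $\Gamma=\Gamma(M,\omega)>0$ such that, if $\rho=e^{2\phi(x)}$ and $|\phi'|\le k$, then
\[
\frac12\frac d{dt}\int_\Omega w^2\rho+\frac12\int_\Omega|\nabla w|^2\rho\le \Gamma k^2\int_\Omega w^2\rho+\Phi(t)\int_\Omega\phi'w^2\rho+\int_\Omega w(\cL w)\rho
\]
for all $w$ for which these integrals converge.
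\end{lemma}

\begin{proof}
Integration by parts gives
\[
\frac12\frac d{dt}\int w^2\rho+\int|\nabla w|^2\rho=\int w(\cL w)\rho-2\int\phi'ww_x\rho+\int\phi'q_1w^2\rho .
\]
Let $\bar w$ be the mean of $w$ over $\omega$. By the Poincar\'e inequality,
\[
\Big|\int_\omega(q_1-\Phi)w^2dy\Big|=\Big|\int_\omega(q_1-\Phi)(w^2-\bar w^2)dy\Big|\le CM\|\nabla_yw\|_{L^2(\omega)}\|w\|_{L^2(\omega)}.
\]
Young's inequality finishes the proof.
\end{proof}

We now show that burned regions expand at a positive speed, uniformly in the flow. As in the burning rate bounds of \cite{CKOR}, the point is that reaction and dissipation cannot both be small.

\begin{lemma}\label{Lspread}
Let $\Phi\equiv0$. There are $c_0,R_0>0$, and $\tau_\eps$ for each $\eps>0$, depending only on $f,\omega,M$, with the following property. If $u(t,\cdot)\ge\theta_1$ for $|x-x_0|\le R_0$, then
\[
u(t+s,x,y)\ge1-\eps\qquad\text{whenever}\qquad s\ge\tau_\eps+|x-x_0|/c_0 .
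\]
\end{lemma}

\begin{proof}
First let $u(0,\cdot)=\theta_1\one_{x\le0}$, and put $w=(\theta_1-u)_+$ and $\delta=\theta_1-\theta_0$. Comparison with exponentials shows that $w$ decays faster than any exponential as $x\to-\infty$. We have $w\cL w=-wf(u)\le-cw^2\one_{w<\delta}$. On each line $y=\text{const}$,
\begin{align*}
\int_\R\big(w_x^2+w^2\one_{w<\delta}\big)e^{-2kx}dx&\ge\int_\R\partial_x\big(\min\{w,\delta\}^2\big)e^{-2kx}dx\\
&=2k\int_\R\min\{w,\delta\}^2e^{-2kx}dx\ge2k\delta^2\int_\R w^2e^{-2kx}dx .
\end{align*}
Hence Lemma \ref{Lenergy} shows that $E=\int_\Omega w^2e^{-2kx}$ satisfies $E'\le2(\Gamma k^2-c'k)E$, with $c'>0$ independent of $k$. Fixing a small $k>0$, we get $E(t)\le Ce^{-2\gamma t}$ with $\gamma>0$. The integral of $w^2$ over $\{x\le\gamma t/2k\}$ thus tends to $0$, and by regularity $u\ge\theta_0$ for $x\le\gamma t/2k-1$ and large $t$. By (U) there is $T_0$ such that $u(T_0,\cdot)\ge(1+\theta_1)/2$ for $x\le1$.

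Choose $R_0$ with $2e^{(K+M+1)T_0-R_0}\le(1-\theta_1)/2$. Suppose that a solution is at least $\theta_1$ for $x\in[a,b]$, where $b-a\ge2R_0$. By the above and \eqref{local}, after time $T_0$ it is at least $\theta_1$ for $x\in[(a+b)/2,b+1]$, and by reflection for $x\in[a-1,b+1]$. In the setting of the lemma we therefore have $u(t+jT_0,\cdot)\ge\theta_1$ for $|x-x_0|\le R_0+j$. Now (U) gives the claim with $c_0=1/T_0$.
\end{proof}

If $\Phi\equiv0$, every right-facing transition front thus satisfies, for some $C$,
\begin{equation}\label{speeds}
Ct\le X(t)\le c_0t+C\quad\text{for }t\le-C,\qquad X(t)\ge-C\quad\text{for }t\ge C.
\end{equation}
The last two inequalities follow from Lemma \ref{Lspread}. For the first, compare $u$ with a small solution of $\xi'=f(\xi)$ by means of \eqref{local}. This gives $X(t+s)\le X(t)+C$ for $s\in[0,1]$, which can be iterated.

When $f'(0)>0$, we rescale time and space so that $f'(0)=1$, and fix $\lambda\ge1$ with $|f(u)-u|\le\lambda u^2/2$ on $[0,1]$. The following is an explicit version of a device from \cite{Z12,TZZ}.

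\begin{lemma}\label{Lsubsuper}
Let $f'(0)=1$ and $\kappa_0=(4+4\lambda)^{-1/2}$. If $v>0$, $\cL v=v$ and $|\nabla v|\le\kappa_0v$, then
\[
U_-=\frac v{1+\lambda v}\qquad\text{and}\qquad U_+=\min\Big\{1,\frac v{(1-\lambda v)_+}\Big\}
\]
are a subsolution and a supersolution of \eqref{main}.
\end{lemma}

\begin{proof}
We compute $\cL U_-\le U_-(1-\lambda U_-)(1+2\lambda\kappa_0^2U_-)\le U_--\lambda U_-^2/2$. Where $U_+<1$, we have $\cL U_+\ge U_+(1+\lambda U_+)(1-2\lambda\kappa_0^2U_+)\ge U_++\lambda U_+^2/2$.
\end{proof}

\section{The case $f'(0)=0$: The proofs of Theorems \ref{T1} and \ref{T2}(ii)}\label{S3}

Passing to the frame that moves with velocity $\Phi(t)e_1$, we may assume $\Phi\equiv0$. This at most doubles $M$. A $T$-periodic flow becomes one with
\begin{equation}\label{relper}
q(t+T,x-\ell,y)=q(t,x,y),\qquad\ell=T\bar\Phi .
\end{equation}
By reflection, we only need to find a right-facing front in the following two cases:
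\begin{itemize}
\item[(a)] $f$ is degenerate monostable;
\item[(b)] $f$ is an ignition reaction and \eqref{relper} holds with $\ell\ge0$.
\end{itemize}
All constants in this section depend only on $f,\omega,M$, and in case (b) also on $T,\ell$.

\begin{proposition}\label{Pwidth}
Assume (a) or (b), and let $u$ be the solution with $u(s_0,\cdot)=\theta_1\one_{x\le b}$. There is a Lipschitz function $G$ on $[s_0+1,\infty)$ with $0\le G'\le C_1$, and for each $\eps>0$ there is $L_\eps\ge1$, such that for $t\ge s_0+L_\eps$,
\[
u(t,\cdot)\ge1-\eps\ \text{ for }x\le G(t)-L_\eps,\qquad u(t,\cdot)\le\eps\ \text{ for }x\ge G(t)+L_\eps .
\]
\end{proposition}

This implies both theorems. Indeed, fix $z_0\in\Omega$ and let $s_0=-n$. The value $u(0,z_0)$ is continuous in $b$. It tends to $0$ as $b\to-\infty$, and to a limit larger than $\theta_1\ge1/2$ as $b\to\infty$. So we can choose $b$ with $u(0,z_0)=1/2$. The corresponding $G_n(0)$ are then bounded. A subsequence of the pairs $(u_n,G_n)$ converges locally uniformly to a global in time solution and a function $X$ that satisfy \eqref{front}.

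\subsection*{The proof of Proposition \ref{Pwidth}}

As in \cite{Z13}, we track the exponential tail of $u$ and show that it can only move fast where the reaction is active. The new issue is that an active spot may be blown out, or carried far away by the flow.

We may take $s_0=b=0$. Let $k=c_0/16\Gamma$ and define $F(t)$ by
\[
\int_\Omega u^2e^{2k(x-F(t))}dz=1 .
\]
The integral converges because $u$ decays faster than any exponential. By Lemma \ref{Lenergy},
\begin{equation}\label{Fprime}
F'\le\frac{c_0}{16}+\frac1k\int_\Omega uf(u)e^{2k(x-F)}dz\le C_1:=c_0+\frac Kk .
\end{equation}
Regularity implies that for $t\ge1$,
\begin{equation}\label{tail}
u(t,\cdot)\le\eps\qquad\text{for }x\ge F(t)+C_\eps .
\end{equation}
Since $f'(0)=0$, there is $\eta\in(\theta,1)$ such that $f(u)\le c_0ku/16$ on $[0,\eta]$. Choose $R$ so that $u<\eta$ for $x\ge F+R$ and $t\ge1$, and so that the region $x\le F-R$ contributes at most $c_0/8$ to the middle expression in \eqref{Fprime}.

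Call $t\ge1$ {\it active} if $u(t,z)=\eta$ at some point with $|x-F(t)|\le R$. At any other time $u<\eta$ for $x\ge F-R$, so $F'\le c_0/4$. Let
\[
G(t)=\max_{1\le s\le t}\Big[F(s)+\frac{c_0}4(t-s)\Big].
\]
Then $G\ge F$, so \eqref{tail} gives the second claim of the proposition. Moreover $c_0/4\le G'\le C_1$, and $G'=c_0/4$ almost everywhere outside the set $\mathcal A$ of active times at which $G=F$.

Given $L$, put $t_j=1+jL$ and $G_j=G(t_j)$ for $j\ge0$. Call $j$ {\it fast} if $G_{j+1}-G_j\ge c_0L/2$. In that case
\begin{equation}\label{manyactive}
|\mathcal A\cap[t_j,t_{j+1}]|\ge\frac{c_0L}{4C_1}.
\end{equation}

\begin{lemma}\label{Lignite}
There are $L$ and $C$ such that for each fast $j$ we have $u(t,\cdot)\ge\theta_1$ for $|x-x_0|\le R_0$, for some $t\in[t_{j+1},t_{j+2}]$ and some $x_0$ with $|x_0-G_j|\le C$.
\end{lemma}

Let us first finish the proof of the proposition. By Lemmas \ref{Lignite} and \ref{Lspread}, there is $\tau'_\eps$ such that for each fast $j$,
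\begin{equation}\label{seed}
u(t,x,y)\ge1-\eps\qquad\text{if }x\ge G_j\ \text{ and }\ t\ge t_j+\tau'_\eps+(x-G_j)/c_0 .
\end{equation}
We also apply Lemma \ref{Lspread} to the initial datum, noting that $G_0=F(1)\le C$. After increasing $\tau_\eps'$, we find that \eqref{seed} holds for $j=0$ too, and that $u\ge1-\eps$ for $x\le G_0$ and $t\ge\tau'_\eps$.

Now let $G_0<x\le G(s)$. Then $x=G(s')$ for some $s'\le s$, say $s'\in[t_i,t_{i+1}]$. Let $j$ be the largest fast index not exceeding $i$, or $j=0$ if there is none. Then $x-G_j\le2C_1L+c_0(s'-t_j)/2$. So \eqref{seed} gives $u(t,x,y)\ge1-\eps$ for $t\ge s+\tau_\eps'+2C_1L/c_0$. Since $G'\le C_1$, the first claim of the proposition follows. \qed

\subsection*{The proof of Lemma \ref{Lignite}}

Here $c,C$ are independent of $L$, which is large. Let $\rho=e^{-|x-G_j|/L}$, $I=[t_j,t_{j+2}]$, and
\[
m(t)=\int_\Omega u\rho,\qquad P=\int_I\!\int_\Omega f(u)\rho,\qquad Q=\int_I\!\int_\Omega|\nabla u|^2\rho .
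\]

{\it Step 1: the total reaction is $O(L)$.} Lemma \ref{Lenergy} gives $Q\le CL+2P$. We also have
\[
m'=\int_\Omega f(u)\rho+\int_\Omega(q_1u-u_x)\rho'.
\]
Since $\Phi=0$, we have $|\int_\omega q_1u\,dy|\le C\|\nabla_yu\|_{L^2(\omega)}$. Using $|\rho'|\le\rho/L$ and the Schwarz inequality, we get
\begin{equation}\label{mass}
\int_I\Big|m'-\int_\Omega f(u)\rho\Big|\,dt\le C\sqrt Q .
\end{equation}
As $0\le m\le CL$, it follows that $P\le CL+C\sqrt Q$, and hence $P+Q\le CL$.

{\it Step 2: a large set is above the ignition temperature.} We claim that there are $a\in(\theta,\theta_1)$ and $A$, independent of $L$, such that
\begin{equation}\label{bigset}
\big|\{(t,z):\ t\in[t_{j+1},t_{j+2}],\ |x-G_j|\le AL,\ u(t,z)\ge a\}\big|\ge cL^2 .
\end{equation}

In case (a), at each time in $\mathcal A\cap[t_j,t_{j+1}]$ we have $u=\eta$ at a point with $|x-G_j|\le C_1L+R$. By regularity, $\int f(u)\rho\ge c$ at such times. Then \eqref{manyactive} and \eqref{mass} give $m(t)\ge cL-C\sqrt L$ for all $t\in[t_{j+1},t_{j+2}]$. The sets $\{u<a\}$ and $\{|x-G_j|>AL\}$ contribute at most $2|\omega|(a+e^{-A})L$ to $m$. So \eqref{bigset} holds for small $a$ and large $A$.

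In case (b), Lemma \ref{Lspread} lets us replace $(T,\ell)$ by a fixed multiple so that $u(T,\cdot)\ge\theta_1$ for $x\le0$. Since $\ell\ge0$, the inequality
\begin{equation}\label{monot}
u(t+T,x-\ell,y)\ge u(t,x,y)
\end{equation}
holds at $t=0$, and then for all $t\ge0$ by \eqref{relper}. By \eqref{manyactive}, we can pick at least $cL$ times $s_1<s_2<\dots$ in $\mathcal A\cap[t_j,t_{j+1}]$ with gaps of at least $4(2R+1)/c_0$. Let $u(s_i,x_i,y_i)=\eta$ and $|x_i-G(s_i)|\le R$. Then $x_{i+1}\ge x_i+1$.

By \eqref{monot}, $u\ge\eta$ at all the points $(s_i+nT,x_i-n\ell,y_i)$, $n\ge0$. These points are uniformly separated, because $x+\ell t/T$ differs by at least $1$ for different $i$, and $t$ differs by at least $T$ for the same $i$ and different $n$. At least $cL^2$ of them have $t\in[t_{j+1},t_{j+2}-1]$, and for those $|x-G_j|\le(C_1+2\ell/T)L+R$. Each has a neighborhood of a fixed size on which $u\ge(\theta+\eta)/2$. This proves \eqref{bigset}.

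{\it Step 3: a long interval is burned.} By \eqref{bigset}, the set $\{|x-G_j|\le AL,\ u\ge a\}$ has measure at least $cL$ for a set of times of measure at least $cL$. Since $P\le CL$, at one of these times we have $\int f(u)\rho\le C$. Fix this time, and consider the cells $[i,i+1]\times\bar\omega$, $i\in\mathbb Z$, that meet $\{|x-G_j|\le AL\}$.

At least $cL$ cells contain a point with $u\ge a$. At most $C$ cells contain a point with $u\in[a,\theta_1]$, since a neighborhood of such a point contributes at least $c$ to $\int f(u)\rho$. Removing the latter cells leaves at most $C+1$ runs of consecutive cells. On each run either $u<a$ or $u>\theta_1$ throughout. So $u>\theta_1$ on a run of length at least $(cL-C)/(C+1)$. This exceeds $2R_0$ once $L$ is fixed large enough. \qed

\section{Time-periodic flows and $f'(0)>0$: The proof of Theorem \ref{T2}(i)}\label{S4}

In view of Theorem \ref{T1} we may assume $f'(0)=1$, and by reflection we only need a right-facing front. We now work in the original frame. Following \cite{NRRZ,Z12}, we build the front on a separated solution of the linearized equation. For a positive $T$-periodic function $\varphi$, let
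\[
W(x)=\log\max_{t,y}\varphi(t,x,y).
\]

\begin{lemma}\label{Lfloquet}
There are $\eta\in(-1,1)$, $\beta,C>0$, and a positive $T$-periodic solution of $\cL\varphi+\eta\varphi=0$ such that $|\nabla\varphi|\le\kappa_0\varphi$ and
\begin{equation}\label{decay}
W(b)\le W(a)-\beta(b-a)+C\qquad\text{for all }a\le b.
\end{equation}
\end{lemma}

We will repeatedly use a consequence of periodicity, the Harnack inequality and Schauder estimates. If $|\eta|\le1$ and $\varphi>0$ is a periodic solution on $|x-x_0|<2$, then $\log\varphi-W(x_0)$ is bounded in the parabolic $C^{2,1/2}$ norm on $|x-x_0|\le1$, uniformly in $x_0$ and $\eta$.

Given the lemma, let $v=e^{(1+\eta)t}\varphi$, so that $\cL v=v$. Take $U_-\le U_+$ from Lemma \ref{Lsubsuper}. A subsequence of the solutions equal to $U_-$ at time $-n$ converges to a global in time solution $u$ with $U_-\le u\le U_+$. Choose $X(t)$ with $W(X(t))=-(1+\eta)t$. By \eqref{decay}, we have $|X(t)-X(s)|\le C(1+|t-s|)$ and
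\[
v\le Ce^{-\beta(x-X(t))}\ \text{ for }x\ge X(t),\qquad v\ge ce^{\beta(X(t)-x)}\ \text{ for }x\le X(t).
\]
The first bound gives the second limit in \eqref{front}. The second gives $u\ge1/2\lambda$ for $x\le X(t)-C$, and then (U) gives the first limit in \eqref{front}. \qed

\subsection*{The proof of Lemma \ref{Lfloquet}}

{\it Step 1: construction.} Let $S(t,s)$ be the evolution operator of $\cL$. For a non-negative bump function $g_n(x)$, put
\[
\varphi_n(t)=\int_{-\infty}^te^{-\eta(t-s)}S(t,s)g_n\,ds .
\]
When the integral converges, $\varphi_n$ is positive, periodic, and solves $(\cL+\eta)\varphi_n=g_n$. The supports of the $g_n$ will tend to infinity. So after normalization, a subsequence of the $\varphi_n$ converges to a positive periodic solution $\varphi$ of $(\cL+\eta)\varphi=0$.

If $\bar\Phi\ge0$, we take $\eta\in(0,1)$ and $g_n$ supported in $[-n-1,-n]$. The integral converges in $L^\infty$. If $\beta>0$ and $\beta^2+M\beta=\eta$, then $(\cL+\eta)e^{-\beta x}\ge0$. The maximum principle on $\{x\ge a\}$, applied to $\varphi_n$, gives \eqref{decay} with $C=0$.

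If $\bar\Phi<0$, we take a small $\eta<0$ and $g_n$ supported in $[n,n+1]$. Let $0<k\le|\bar\Phi|/2\Gamma$ and $|\eta|\le k|\bar\Phi|/4$. By Lemma \ref{Lenergy}, the norm of $e^{-\eta(t-s)}S(t,s)$ on $L^2(e^{2kx}dz)$ is at most $Ce^{-k|\bar\Phi|(t-s)/4}$. So the integral converges in this space, and any periodic function in it is bounded by $C_k$ times its image under $\cL+\eta$.

Apply this to $\chi_0(x-b)\varphi_n$, where $b\le n-3$ and $\chi_0$ is a smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Its image is supported in $b\le x\le b+1$, and is bounded by a constant times the maximum of $\varphi_n$ at $x=b$. In the limit we obtain
\[
W(a)\le W(b)+k(b-a)+C_k\qquad(a\le b).
\]

Let $\ell=T\bar\Phi$. In both cases we have shown that for each $\eps>0$ there is $C_\eps$ such that, for all small enough $|\eta|$,
\begin{equation}\label{subexp}
\ell\,(W(b)-W(a))\le\eps(b-a)+C_\eps\qquad(a\le b).
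\end{equation}

{\it Step 2: decay.} The function $w=\log\varphi$ satisfies $\cL w=|\nabla w|^2-\eta$. Let
\[
r(x)=\max_{t,y}\big(|w-W(x)|+|\nabla w|\big),
\]
so that $r\le C$. Integration over $(0,T)\times(a,b)\times\omega$ gives
\begin{equation}\label{identity}
\int_0^T\!\!\int_a^b\!\!\int_\omega|\nabla w|^2=\eta T|\omega|(b-a)+\ell|\omega|\big(W(b)-W(a)\big)+O\big(r(a)+r(b)\big).
\end{equation}
The left side is non-negative. So if $\bar\Phi<0$, then \eqref{decay} holds with $\beta=\eta/\bar\Phi>0$.

{\it Step 3: the gradient bound.} Suppose that $\sup|\nabla w|>\kappa_0$ for a sequence $\eta\to0$. Translate in $x$, normalize, and pass to the limit. We obtain a $T$-periodic flow with the same flux, and a non-constant positive periodic solution of $\cL\varphi=0$ in this flow. It satisfies \eqref{subexp} for every $\eps>0$, and \eqref{identity} with $\eta=0$.

It follows that the left side of \eqref{identity} is $o(b-a)$ as $b-a\to\infty$. So there are $a_j\to-\infty$ and $b_j\to\infty$ such that the integrals of $|\nabla w|^2$ over $|x-a_j|\le1$ and $|x-b_j|\le1$ tend to $0$. By the Schauder bounds, $\nabla w$ and $D^2w$ tend to $0$ at $x=a_j,b_j$. By the equation, so does $w_t$. Hence $r(a_j)+r(b_j)\to0$.

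Integrating $\cL\varphi=0$ shows that
\[
\int_0^T\!\!\int_\omega(q_1\varphi-\varphi_x)\,dy\,dt=e^{W(x)}\big(\ell|\omega|+O(r(x))\big)
\]
is independent of $x$. If $\ell\ne0$, this implies $W(b_j)-W(a_j)\to0$. So for any $\ell$, the right side of \eqref{identity} tends to $0$ along $(a_j,b_j)$. Then $\nabla w\equiv0$ and $\varphi$ is constant, a contradiction. \qed

\section{A decelerating stirred region: The proof of Theorem \ref{T3}(i)}\label{S5}

We normalize $f'(0)=1$. The argument uses a scheme from \cite{NRRZ}. Fast growth in a favorable region forces a global in time solution to be very small there in the distant past, and this bound is then propagated forward by exponential supersolutions. Here the growth rate is constant, and the favorable region is a moving one created by the flow.

\subsection*{The flow}

Fix $B\in C_c^\infty(\omega;\R^{d-1})$ with $b:=\nabla_y\cdot B\not\equiv0$. The principal Neumann eigenvalue
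\[
\mu(k)=\max_{\|\psi\|_{L^2(\omega)}=1}\int_\omega\big(kb\psi^2-|\nabla\psi|^2\big)
\]
is convex and analytic in $k$, and $\mu(0)=0$. Since $\int b=0$, testing with multiples of $1+\eps kb$, for a small fixed $\eps$, gives $\mu(k)\ge ck^2$ for $|k|\le1$. By convexity, $\mu(k)\ge c\min\{k^2,|k|\}$ for all $k$. For an amplitude $A>0$ let
\[
H(k)=k^2+\mu(Ak),\qquad D=1+\tfrac c2\min\{A^2,A/3\},\qquad\kappa=D^{-1/2}.
\]
Then
\begin{equation}\label{Hlower}
H(k)>Dk^2\qquad\text{for }0<k\le3 .
\end{equation}
If $f$ is KPP, $A$ can be arbitrary. Otherwise we take it so large that $\kappa\le\kappa_0$.

For $\alpha\in(0,1/2]$ define
\[
\sigma=\frac{2\sqrt{D(1+2\alpha)}}{1+\alpha},\qquad g(\tau)=\sigma\tau^{1+\alpha},\qquad h(\tau)=\tau^{1+2\alpha}-\tau .
\]
On $(0,1]$ we then have
\begin{equation}\label{gh}
0<g'\le3\sqrt D,\qquad -h'=1-\frac{(g')^2}{4D}.
\end{equation}
As $\alpha\to0$, we have $\kappa\sigma-\kappa^2\to2-1/D>1$. We fix $\alpha$ so that
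\begin{equation}\label{gamma}
\kappa\sigma-\kappa^2=1+2\gamma\qquad\text{with }\gamma>0 .
\end{equation}

For $n\ge3$ let $N_n=n!$ and $Y_n(t)=N_ng(|t|/N_n)$. Let $\zeta_n$ be cut-offs with uniformly bounded derivatives, equal to $1$ on $[-N_n,-N_{n-1}-2]$ and supported in $(-N_n-1,-N_{n-1}-1)$. With $\chi_0$ as in Section \ref{S4}, put
\[
\chi(t,x)=\sum_{n\ge3}\zeta_n(t)\,\chi_0(x-Y_n(t))\,\chi_0(-x-Y_n(t)),\qquad q=A\,\big(\chi\,b(y),\,-\chi_x\,B(y)\big).
\]
This is a smooth flow with zero flux, and its $C^m$ norm is at most $C_mA$ for $A\le1$. For $t\in[-N_n,-N_{n-1}-2]$ we have
\begin{equation}\label{regions}
q=Ab(y)e_1\ \text{ for }|x|\le Y_n(t),\qquad q=0\ \text{ for }|x|\ge Y_n(t)+1 .
\end{equation}
Reflection only replaces $B$ by $-B$, which preserves \eqref{Hlower}. So it suffices to rule out right-facing fronts.

\subsection*{Non-existence of transition fronts}

Assume that $u$ is a right-facing transition front, and write $N=N_n$. The main step is a bound at the edge of the stirred region.

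\begin{lemma}\label{Ledge}
Let $\tau_0\in(0,1)$ and $\eps>0$. For all large $n$ and all $\tau\in[\tau_0,1]$,
\[
u(-N\tau,-Ng(\tau)-1,y)\le e^{N(h(\tau)+\eps)} .
\]
\end{lemma}

Let us show how this leads to a contradiction. By \eqref{speeds}, there is $C_*>\sigma$ such that
\begin{equation}\label{behind}
u(t,C_*t,y)\to1\qquad\text{as }t\to-\infty .
\end{equation}
Define $\rho_*$ by $C_*\kappa\rho_*^\alpha=1/2$, and fix $\tau_0\in(0,1)$ with $C_*\kappa\tau_0\le\gamma\rho_*^{1+2\alpha}$. By \eqref{regions}, for large $n$ the flow vanishes on
\[
\mathcal R_n=\{-N\le t\le-N\tau_0,\ x\le-Y_n(t)-1\}.
\]
For $\rho\in[\tau_0,1]$ let $k_\rho=\kappa\rho^\alpha$ and
\[
v_\rho(t,x)=\exp\big((1+k_\rho^2)t-k_\rho x-\gamma N\rho^{1+2\alpha}\big).
\]
For $t=-N\tau$ and $x\le-Ng(\tau)$ we have
\[
N^{-1}\log v_\rho\ge-\tau-k_\rho^2\tau+k_\rho g(\tau)-\gamma\rho^{1+2\alpha}.
\]
By \eqref{gamma}, the right side equals $h(\tau)+\gamma\tau^{1+2\alpha}$ when $\rho=\tau$. Let $\eps=\gamma\tau_0^{1+2\alpha}/2$. By compactness, there is a finite set of values of $\rho$, containing $1$ and independent of $n$, such that for each $\tau\in[\tau_0,1]$ the right side exceeds $h(\tau)+\eps$ for one of them. Let $v$ be the sum of the corresponding $v_\rho$.

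On $\mathcal R_n$ we have $\cL v=v$ and $|\nabla v|\le\kappa v$. Let $U=\min\{1,v\}$ in the KPP case, and let $U=U_+$ from Lemma \ref{Lsubsuper} otherwise. Then $U$ is a supersolution and $U\ge\min\{1,v\}$. At $t=-N$ we have $v\ge e^{\gamma N}$, so $U=1$. On the lateral boundary $x=-Y_n(t)-1$ we have $u\le U$ by Lemma \ref{Ledge}. Hence $u\le U$ on $\mathcal R_n$.

For large $n$, the point $(t,x)=(-N\tau_0,-C_*N\tau_0)$ lies in $\mathcal R_n$. There,
\[
N^{-1}\log v_\rho\le-\tau_0+C_*\kappa\rho^\alpha\tau_0-\gamma\rho^{1+2\alpha}\le-\tau_0/2,
\]
as one sees by considering $\rho\le\rho_*$ and $\rho>\rho_*$ separately. So $u$ tends to $0$ at these points, contradicting \eqref{behind}. \qed

\subsection*{The proof of Lemma \ref{Ledge}}

We need compactly supported subsolutions that move through the shear flow. We obtain them from complex exponents, a classical method (compare \cite{AW,MR}).

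\begin{lemma}\label{Lbox}
For each $s\in(0,3\sqrt D]$ there are $\delta,L>0$ and a Lipschitz function $\Psi_s\ge0$, supported in $[0,L]\times\bar\omega$ and with $\max\Psi_s=1$, such that
\[
a(t)\Psi_s(x-st,y),\qquad a(t)=a_0e^{(1-s^2/4D)t},
\]
is a subsolution of \eqref{main} with $q=Ab(y)e_1$ as long as $0<a(t)\le\delta$.
\end{lemma}

\begin{proof}
We first check that $H(k)-sk>-s^2/4D$ for all real $k$. This is clear for $k\le0$, and it follows from \eqref{Hlower} for $0<k\le3$. For $k>3$, convexity gives $H(k)\ge kH(3)/3>3Dk\ge sk$.

Since $H''\ge2$, the function $H(k)-sk$ has a non-degenerate minimum at some $k_0$. Take $\Lambda>-s^2/4D$ slightly below the minimum value. The simple eigenvalue $H$ and its eigenfunction $\psi_k$ extend analytically to complex $k$ near $k_0$. So $H(k)-sk=\Lambda$ for some non-real $k$ near $k_0$, and $\psi_k=|\psi_k|e^{i\vartheta(y)}$ is uniformly close to the positive function $\psi_{k_0}$.

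The function $e^{\Lambda t}\,\mathrm{Re}\,(e^{-k(x-st)}\psi_k(y))$ solves $\cL p=0$. Restrict $\mathrm{Re}\,(e^{-kx}\psi_k)$ to the bounded nodal domain $\{|x\,\mathrm{Im}\,k-\vartheta(y)|<\pi/2\}$, extend it by zero, translate and normalize. This defines $\Psi_s$. Then $p=a(t)\Psi_s(x-st,y)$ satisfies $\cL p\le(1-s^2/4D-\Lambda)p$ in the weak sense. The coefficient is less than $f'(0)=1$, so $\cL p\le f(p)$ when $p$ is small.
\end{proof}

Now suppose that Lemma \ref{Ledge} fails along a subsequence, at points $\tau_n\to\tau_*\in[\tau_0,1]$. Since $u\le1$, we have $h(\tau_*)\le-\eps$. The function $h$ is convex and vanishes at $0$ and $1$. After decreasing $\eps$, we may thus assume that $h(\tau_*)+\eps<0$, and that the smaller root $r$ of $h+\eps$ satisfies
\[
2r<\tau_*,\qquad g(2r)\le c_0r .
\]
Note that $h+\eps<0$ on $[2r,\tau_*]$ and $h(r/2)+\eps>0$.

Take a partition of $[r/2,1]$ that does not have $\tau_*$ as a node. On each of its intervals, let $s(\tau)$ be the value of $g'$ at the right endpoint. For $\tau\in[r/2,\tau_n]$ put
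\[
g_n(\tau)=g(\tau_n)-\int_\tau^{\tau_n}s,\qquad h_n(\tau)=h(\tau_n)+\int_\tau^{\tau_n}\Big(1-\frac{s^2}{4D}\Big).
\]
Then $g_n\le g$, because $s\ge g'$. By \eqref{gh}, $g_n$ and $h_n$ are uniformly close to $g$ and $h$ if the partition is fine. We fix the partition so that, for some $c>0$ and all large $n$,
\begin{equation}\label{polygon}
g_n\ge c\ \text{ on }[r/2,\tau_n],\qquad h_n+\eps\le-c\ \text{ on }[2r,\tau_n],\qquad h_n(r/2)+\eps\ge c .
\end{equation}
Only finitely many speeds $s$ occur, so we can use the same $\delta$ and $L$ for all of them in Lemma \ref{Lbox}.

Starting at $t=-N\tau_n$, we follow the polygonal path $x=-Ng_n(|t|/N)$. On a segment with speed $s$ we place below $u$ the subsolution
\[
a(t)\,\Psi_s\big(x+Ng_n(|t|/N),y\big).
\]
For large $n$ its support lies in $-Y_n(t)\le x\le0$, where the flow is the shear flow by \eqref{regions}. We spend the first unit of time of each segment on the Harnack inequality. It puts the new subsolution below $u$, at the cost of multiplying the amplitude by a constant in $(0,1)$ independent of $n$. On the first segment we start from the assumed lower bound on $u$.

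This construction can be continued as long as $a(t)\le\delta$, and it gives
\[
\log a(t)=N\big(h_n(|t|/N)+\eps\big)+O(1).
\]
By \eqref{polygon}, $a$ first reaches $\delta$ at some time $t_n\in[-2rN,-rN/2]$. At that time $u\ge\delta$ at a point with
\[
x\ge-Ng(|t_n|/N)\ge c_0t_n/2 .
\]
But $X(t_n)\le c_0t_n+C$ by \eqref{speeds}, so $x-X(t_n)\to\infty$. This contradicts \eqref{front}. \qed

\section{A moving vortex: The proof of Theorem \ref{T3}(ii)}\label{S6}

Let $p$ be a smooth non-decreasing function with $p(s)=s$ for $s\le\theta_0$ and $p(s)=\theta_1$ for $s\ge1$. Put
\[
\phi(z)=p\big((|z/R|^{-d}-1)_+\big).
\]
This function is subharmonic where $\phi<\theta_0$, and $\Delta\phi\ge-CR^{-2}$ elsewhere. We fix $R$ so large that $-\Delta\phi\le f(\phi)$. Note that $\phi$ is supported in $\bar B_R$ and $\phi(0)=\theta_1$.

Let $a=R+1$. After a translation, we may assume that $\Omega$ contains $\bar B_a$. Take a radial $\chi\in C_c^\infty(B_a)$ equal to $1$ on $B_R$, and let
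\[
q_0=\big(\partial_{y_1}(y_1\chi),-\partial_x(y_1\chi),0,\dots,0\big),\qquad q_S=S(q_0-e_1).
\]
Then $q_0=e_1$ on $B_R$. The steady flow $q_S$ has flux $-S$, vanishes on $B_R$, and equals $-Se_1$ for $|x|\ge a$. In particular, $\phi$ is a stationary subsolution for this flow, whatever the value of $S$. So the pocket $B_R$ keeps burning once it is lit. The next lemma shows that it cannot hold the flame when $S$ is large.

\begin{lemma}\label{Lblow}
There are $S\ge K+2$, $x_1<-a$ and $C$ with the following property. If $u$ solves \eqref{main} with $q=q_S$ on $[0,t]$, and $u(0,\cdot)\le\theta/2+e^{b-x}$ for some $b\ge a$, then
\[
u(t,x,y)\le\theta+e^{b+C-x-t}\qquad\text{for }x\le x_1 .
\]
\end{lemma}

\subsection*{Non-existence of transition fronts}

Assume first that $u$ is a right-facing front for the flow $q_S$. If $X$ were bounded above along a sequence of times tending to $-\infty$, the lemma would give $u(0,\cdot)\le\theta$ for $x\le x_1$, which is impossible. So $X(t)\to+\infty$ as $t\to-\infty$. Then $u\ge\phi$ at all very negative times, and hence at all times. Thus $X$ is bounded below, and $u\ge\theta_1$ for all $t$ at some fixed $x\le x_1$. This contradicts the lemma as $t\to\infty$, and proves the second claim of Theorem \ref{T3}(ii).

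For the first claim, let $Y$ be a smooth function with bounded derivatives such that $Y=0$ for $t\le0$, $|Y'|\le S$, and $Y'=(-1)^nS$ on $[n!,(n+1)!-1]$ for $n\ge2$. Consider the flow
\[
q(t,x,y)=Y'(t)\,q_0(x-Y(t),y),
\]
which has zero flux. Reflection replaces $Y$ by $-Y$, which only exchanges the roles of even and odd $n$. So it is enough to consider a right-facing front $u$. The function $\hat u(t,x,y)=u(t,x+Y(t),y)$ solves \eqref{main} with the flow $Y'(t)(q_0-e_1)$, for which $\phi$ is again a subsolution.

Along odd $n$ we have $Y((n+1)!-1)\to-\infty$, while $X$ is bounded below at these times by \eqref{speeds}. So $\hat u\ge\phi$ at some time, and hence at all later times. Therefore $X-Y$ is bounded below for large $t$, and there is $x_2\le x_1$ with
\begin{equation}\label{stuck}
\hat u(t,x_2,y)\ge\theta_1\qquad\text{for all large }t.
\end{equation}

Choose $b\ge a$ with $u(0,\cdot)\le\theta/2+e^{b-x}$. The function $\min\{1,\theta/2+e^{b+St-x}\}$ is a supersolution for $t\ge0$, because $q=0$ wherever it is below $1$. Hence $\hat u(n!,\cdot)\le\theta/2+e^{b+2Sn!-x}$. For even $n$ we apply Lemma \ref{Lblow} on $[n!,(n+1)!-1]$ and get
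\[
\hat u((n+1)!-1,x_2,y)\le\theta+\exp\big(b+2Sn!+C-x_2-n\cdot n!+1\big).
\]
The right side tends to $\theta<\theta_1$, contradicting \eqref{stuck}. \qed

\subsection*{The proof of Lemma \ref{Lblow}}

Let $S\ge K+2$. The function $V_0=\min\{1,\theta/2+e^{a-x}\}$ is a stationary supersolution. So the solution $v$ with $v(0,\cdot)=V_0$ decreases, locally uniformly, to a stationary solution $V\in[\theta/2,V_0]$. Put $w=V-\theta/2$ and $m(x)=\int_\omega w\,dy$. Note that $f(V)\le Kw$.

For $x\le-a$, integration of the equation over $(x,\infty)\times\omega$ gives
\[
Sm(x)+m'(x)=I(x):=\int_x^\infty\!\!\int_\omega f(V)\le K|\omega|(2a+1)+K\int_x^{-a}m .
\]
Since $m$ is bounded and $|I'|\le K|\omega|$, we have
\[
m(x)=\int_0^\infty e^{-Sr}I(x-r)\,dr\le\frac{I(x)}S+\frac{K|\omega|}{S^2}.
\]
Gronwall's inequality now gives $m\le C/S$ on $[-a-3S,-a]$, with $C$ independent of $S$.

Let $x_1=-a-2S$. The function $\tilde w(t,x,y)=w(x-St,y)$ satisfies $\tilde w_t\le\Delta\tilde w+K\tilde w$ for $-1\le t\le0$ and $|x-x_1|\le1$. Its $L^1$ norm on this set is at most $2C/S$. The local $L^1$--$L^\infty$ bound for non-negative subsolutions yields $w(x_1,y)\le C'/S$, with $C'$ also independent of $S$. We fix $S$ so that $C'/S<\theta/2$. Then there is $t_1$ with $v(t,x_1,y)\le\theta$ for all $t\ge t_1$.

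On $\{x\le x_1\}$ the function $\theta+e^{x_1-x-(t-t_1)}$ is a supersolution, because $S\ge K+2$. It lies above $v$ at $t=t_1$, and at $x=x_1$ for $t\ge t_1$. So it lies above $v$ for all $t\ge t_1$.

Finally, $\min\{1,\theta/2+e^{b-t-x}\}$ is a supersolution for $0\le t\le b-a$. Hence $u(t,\cdot)\le v(t-b+a,\cdot)$ for $t\ge b-a$, and so
\[
u(t,x,y)\le\theta+e^{x_1-x-t+b-a+t_1}\qquad\text{for }x\le x_1,\ t\ge b-a+t_1 .
\]
For smaller $t$ the right side exceeds $1$, so the bound holds for all $t\ge0$. \qed

\end{document}
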